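\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ep}{\epsilon}
\newcommand{\da}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\sa}{\sigma}
\newcommand{\ta}{\theta}
\newcommand{\pl}{\partial}
\newcommand{\pf}{\noindent{\em Proof}. }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\large\bf Finite-Time Pinch-Off of Slender Viscous Jets with Inertia\\ for a Dense Set of Smooth Initial Data}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Finite-time pinch-off is proved for the slender jet equations of Eggers and Dupont, with inertia, viscosity and surface tension all retained. Every smooth periodic initial state, of arbitrary size, is a limit in $C^\infty$ of states with the same length and volume whose radius reaches zero in finite time. One fixed smooth perturbation, applied with any small amplitude $\ep\ne0$, breaks up every analytic jet. It does so within a time of order $\log(1/|\ep|)$, up to a double logarithmic factor. The proof starts from the pointwise Lagrangian equation that Luo, Xin and Zeng used to stabilize gaseous stars with degenerate viscosity. For a jet this equation amplifies the differences between particles. The amplification is combined with regularity in time for rough coefficients and with a Lyapunov functional for the tension.
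\end{abstract}

\section{Introduction}
A slender axisymmetric jet of Newtonian liquid is described, to leading order in its slope, by the following system (cf. \cite{E,ED,EV}):
\begin{equation}\label{jet}
\left\{\begin{aligned}
& r_t+ur_z+\tfrac12 ru_z=0 && \text{in } (\mathbb R/L\mathbb Z)\times(0,T),\\
& u_t+uu_z+\gamma\Big(\frac1r\Big)_z=3\nu\,\frac{(r^2u_z)_z}{r^2} && \text{in } (\mathbb R/L\mathbb Z)\times(0,T),\\
& (r,u)=(r_0,u_0),\quad r_0>0 && \text{at } t=0 .
\end{aligned}\right.
\end{equation}
Here $z$ is the axial position, $r$ the radius, $u$ the axial velocity, $\nu>0$ the kinematic viscosity, and $\gamma>0$ the surface tension divided by the density. Uniform gravity along the axis is removed by passing to a falling frame. We choose units with $\gamma=3\nu=1$. In terms of $h=r^2$ the system reads
\begin{equation}\label{ns}
h_t+(hu)_z=0,\qquad (hu)_t+(hu^2)_z-(\sqrt h)_z=(hu_z)_z .
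\end{equation}
This is the compressible Navier-Stokes system with a viscosity that vanishes at vacuum and with the negative pressure $-\sqrt h$. Formation of vacuum means that the jet breaks into drops.

The basic question about \eqref{jet} is whether this happens in finite time. Computations and asymptotic analysis strongly indicate that it does. Eggers \cite{E} found numerically a self-similar pinching profile, and an infinite family of such profiles was found in \cite{BLS}. When inertia is neglected, the tension depends on time alone and the problem reduces to a nonlocal ODE. For that model, similarity solutions were obtained by Papageorgiou \cite{Pa}, and finite-time breakup was proved by Renardy \cite{R} under conditions on the initial profile (see also \cite{Fo}). These results do not extend to \eqref{jet} by perturbation, since the local Reynolds number of the inertialess similarity solution becomes infinite at breakup. For the full system, Constantin, Drivas, Nguyen and Pasqualotto \cite{CDNP} proved that a smooth solution can be continued as long as its radius stays bounded away from zero. To our knowledge, it has remained open whether any smooth solution of \eqref{jet} actually pinches off in finite time.

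The aim of this paper is to show that such solutions exist, and that their initial data are dense in $C^\infty$. No smallness, symmetry or closeness to a similarity solution is assumed.

Our starting point is the work of Luo, Xin and Zeng \cite{LXZ} on viscous gaseous stars. In Lagrangian variables they write the degenerate viscous term as an exact time derivative and integrate the momentum equation in space. This gives, at each particle, an ODE for a quantity $Z$ made of a power of the density and an integral of the velocity \cite[Lemma 3.6]{LXZ}. The pressure supplies a damping in this ODE, and pointwise bounds then follow from integral estimates of the velocity. For \eqref{ns} the same procedure gives
\[
Z=h+U,\qquad Z_t=\sqrt{Z-U},
\]
where $U$ is a primitive of the velocity. The damping has changed sign. A difference in $Z$ between neighboring particles is amplified at the rate $1/(2r)$.

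Two difficulties separate this instability from a singularity. First, a thread may be so nearly uniform that the instability has nothing to act on, as in the case of the exact cylinder. We show that if many particles undergo a large amplification, then the initial cross-section must be extremely close to a polynomial on some short interval. A suitable lacunary perturbation, though $C^\infty$, excludes this on all relevant scales. The argument needs bounds near a thin particle that do not depend on the spatial oscillation of $h$ or on thinner necks elsewhere. These come from the ODE for $Z$ and from regularity in time. Second, necks may heal, and the kinetic energy of the drops may draw out new threads. We control this with the functional $\int(\sa_+/r)^4$, where $\sa$ is the tension. It decreases in time and stays positive as long as the solution exists. We prove that it would vanish in finite time.

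We close the introduction with some related work. Integrating the momentum equation along particles goes back to \cite{KS}, and variables analogous to $(U,Z)$ were used in viscoelasticity by Pego \cite{Pe}. The derivative of $Z$ is the effective velocity of Bresch and Desjardins \cite{BD}. The tension is the active potential of \cite{CDNP}, where its parabolic equation is derived and used. For positive pressures, these structures lead to global regularity with large data, see \cite{H,CDNP} and, for vacuum free boundaries, \cite{XZZ,CZZ,WZZ}. The sensitivity of a thinning neck to very small disturbances was observed in \cite{BSN}. Perturbations on a sequence of separated scales were used to build singularities of incompressible flows in \cite{CM}. Unlike there, we do not construct the solution scale by scale, but argue by contradiction.

\section{Main Results}
We first recall the local theory \cite{CDNP}. For smooth data with $r_0>0$, problem \eqref{jet} has a unique smooth solution with $r>0$ on a maximal interval $[0,T_*)$, and
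\begin{equation}\label{crit}
T_*<\infty\quad\text{implies}\quad \inf_{0\le t<T_*}\min_z r(z,t)=0 .
\end{equation}

\begin{defi}
The solution pinches off in finite time if $T_*<\infty$.
\end{defi}

The equations are invariant under $(r,u)\mapsto(\kappa r,\kappa^{-1/2}u)(\kappa^{-1/2}z,\kappa^{-1}t)$, so we may assume that $\int_0^Lr_0^2\,dz=2\pi$. Let $x\in\T=\mathbb R/2\pi\mathbb Z$ be the Lagrangian mass variable, $dx=h\,dz-hu\,dt$. Keeping the same letters for the unknowns, we obtain
\begin{equation}\label{lag}
\left\{\begin{aligned}
&(1/h)_t=u_x,\qquad u_t=\sa_x,\qquad \sa:=r+h^2u_x,\qquad r=\sqrt h,\\
&(h,u)(x,0)=(h_0,u_0)(x).
\end{aligned}\right.
\end{equation}
The length $L=\int h^{-1}dx$ is conserved. Integrals in $x$ are taken over $\T$ unless stated otherwise.

Fix an arbitrary sequence of positive numbers $(B_n)_{n\ge0}$. For $A\ge10$, let $\mathcal D(A)$ be the set of smooth pairs $(\bar h_0,u_0)$ on $\T$ with
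\begin{equation}\label{class}
\min\bar h_0\ge 1/A,\qquad \|(\bar h_0,u_0)\|_{H^n}\le AB_n\quad\text{for all } n\ge0 .
\end{equation}
Every smooth pair with $\bar h_0>0$ belongs to such a class for a suitable sequence. With $B_n=e^{n^2}$, the union of the classes $\mathcal D(A)$ contains all analytic and all Gevrey pairs with $\bar h_0>0$. The perturbation will have the form
\begin{equation}\label{psi}
\psi(x)=\sum_{j\ge1}\la_j^{-k_j}\cos(\la_jx),\qquad \la_j=2^{j!},
\end{equation}
where $(k_j)$ is a nondecreasing unbounded sequence of integers with $k_1\ge3$. Then $\psi\in C^\infty(\T)$ and $|\psi|\le1$.

\begin{thm}\label{thm1}
For every sequence $(B_n)$ there is a function $\psi$ of the form \eqref{psi} with the following property. If $A\ge10$, $(\bar h_0,u_0)\in\mathcal D(A)$ and $0<|\ep|\le1/(2A)$, then the solution of \eqref{lag} with
\begin{equation}\label{data}
h_0=\bar h_0+\ep\psi
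\end{equation}
pinches off in finite time. Moreover,
\begin{equation}\label{life}
T_*\le C\log\frac1{|\ep|}\Big(\log\log\frac1{|\ep|}\Big)^3,
\end{equation}
where $C$ depends only on $A$ and $(B_n)$.
\end{thm}

In the original variables we have the following.

\begin{thm}\label{thm2}
Let $r_0>0$ and $u_0$ be smooth on $\mathbb R/L\mathbb Z$. Every $C^\infty$ neighborhood of $(r_0,u_0)$ contains data of the same volume for which the solution of \eqref{jet} pinches off in finite time.

For every smooth solution with $T_*<\infty$, the Lagrangian radius $r(\cdot,t)$ converges uniformly as $t\to T_*$ to a continuous function. The zero set of this function is nonempty and has measure zero. At each of its points $x_*$,
\begin{equation}\label{rate}
r(x_*,t)\le C(T_*-t)^{1/2},\qquad 0\le t<T_* .
\end{equation}
\end{thm}

\begin{rmk}\label{rmk}
The cylinder $\bar h_0=1$, $u_0=0$ is a global solution, so some perturbation is needed. For this pair $T_*\ge c\log(1/|\ep|)$ (see Section 4). Hence \eqref{life} is optimal up to the double logarithm. Since $\psi$ is even, Theorem \ref{thm1} also applies to a liquid bridge with $u=0$ at both ends, for data that extend smoothly by reflection.
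\end{rmk}

\begin{rmk}
The theorems show that the data of global smooth solutions form a set with empty interior. We do not prove that the pinching data contain an open set, nor that the singularity has the profile of \cite{E}. The results concern the model \eqref{jet}, in which the curvature is replaced by its leading term $1/r$.
\end{rmk}

\section{Proof of Theorem \ref{thm1}}
Throughout this section $(h,u)$ is a smooth solution of \eqref{lag} whose data satisfy
\begin{equation}\label{low}
h_0\ge\frac1{2A},\qquad \|(h_0,u_0)\|_{H^2}\le AB_2+10 .
\end{equation}
This holds for \eqref{data}, and also when $\psi$ is replaced by a partial sum. Constants $C,c>0$ depend only on $A$ and $(B_n)$, unless stated otherwise. In particular, $c\le L\le C$. Subtracting a constant from $u$, we assume that $\int u\,dx=0$.

By \eqref{lag}, there is a periodic function $U$ with $U_x=u$, $U_t=\sa$ and $U(0,0)=0$. Set $Z=h+U$. Then
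\begin{equation}\label{ZU}
h_t=r-\sa,\qquad Z_t=r,\qquad U_t=h^2U_{xx}+r,\qquad \sa_{xx}=(1/h)_{tt}.
\end{equation}
Put $\ta=\sa/r$, so that $r_t=(1-\ta)/2$. Differentiating the definition of $\sa$ gives
\begin{equation}\label{sig}
\sa_t=h^2\sa_{xx}-\tfrac12(\ta-1)-2(\ta-1)^2 .
\end{equation}
The amplification exponent of the particle $x$ is defined by
\begin{equation}\label{Lam}
\La(x,t)=\int_0^t\frac{ds}{2r(x,s)} .
\end{equation}

\subsection{Lower-order estimates}
The estimates of this subsection hold for all data satisfying \eqref{low}. Lemma \ref{l1} collects consequences of the energy identity. Lemma \ref{l2} uses the ODE for $Z$ to show that a particle which is still to be strongly amplified has no much thinner neighbor. Lemmas \ref{l3} and \ref{l4} introduce the Lyapunov functional, and show that it is halved in a short time unless many particles have a large exponent $\La$.

\begin{lem}\label{l1}
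For $0\le t<T_*$ and $x,x'\in\T$,
\begin{align}
&\int u^2(x,t)\,dx+\int_0^t\!\!\int h^2u_x^2\,dxds\le C,\qquad |U(x,t)-U(x',t)|\le C|x-x'|^{1/2},\label{en}\\
&h(x,t)\le C(1+t)^2,\label{up}\\
&\int\max_{0\le s\le t}\frac1{r(x,s)}\,dx\le C(1+t)^{1/2}.\label{max}
\end{align}
\end{lem}

\pf Since $(2/r)_t=ru_x$, multiplying $u_t=\sa_x$ by $u$ gives
\[
\frac d{dt}\int\Big(\frac{u^2}2+\frac2r\Big)dx+\int h^2u_x^2\,dx=0 .
\]
This and $U_x=u$ prove \eqref{en}. At time $t$ there is a point $x'$ with $h(x',t)\le2\pi/L$. Integrate $Z_t=r$ at $x$ and at $x'$, subtract, and use \eqref{en}. We find
\[
h(x,t)\le C+\int_0^t\sqrt{h(x,s)}\,ds,
\]
which implies \eqref{up}. Finally,
\[
\int_0^t\!\!\int|(2/r)_s|\,dxds\le\Big(\int_0^t\!\!\int h^2u_x^2\,dxds\Big)^{1/2}\Big(\int_0^t\!\!\int h^{-1}dxds\Big)^{1/2}\le C(Lt)^{1/2},
\]
and \eqref{max} follows. \epf

\begin{lem}\label{l2}
For $0\le t\le T<T_*$ and $x,x'\in\T$,
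\begin{equation}\label{comp}
h(x,t)-h(x',t)\le C|x-x'|^{1/2}+h(x,T)\,e^{\La(x,t)-\La(x,T)} .
\end{equation}
\end{lem}

\pf Let $D=Z(x,\cdot)-Z(x',\cdot)$ and $W=U(x,\cdot)-U(x',\cdot)$. By \eqref{en}, $|W|\le\omega:=C|x-x'|^{1/2}$ at all times. By \eqref{ZU},
\[
h(x,\cdot)-h(x',\cdot)=D-W,\qquad D'=\frac{D-W}{r(x,\cdot)+r(x',\cdot)} .
\]
If $D(t)\le\omega$, the left-hand side of \eqref{comp} is at most $2\omega$. If $D(t)>\omega$, then $D$ is increasing on $[t,T]$. Hence $r(x',\cdot)<r(x,\cdot)$ there, and $(D-\omega)'\ge(D-\omega)/(2r(x,\cdot))$. Therefore
\[
(D(t)-\omega)\,e^{\La(x,T)-\La(x,t)}\le D(T)-\omega\le h(x,T).
\]
Since $h(x,t)-h(x',t)\le D(t)+\omega$, this proves \eqref{comp}. \epf

\begin{lem}\label{l3}
Let $\F(t)=\int\ta_+^4\,dx=\int\sa_+^4h^{-2}dx$. Then $\F>0$ on $[0,T_*)$, and
\begin{align}
&\F'+12\int\sa_+^2\sa_x^2\,dx+6\int\frac{\ta_+^3(\ta-1)^2}{r}\,dx=0,\label{lyap}\\
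&\max_x\sa_+^4\le C(\F+|\F'|).\label{sup}
\end{align}
\end{lem}

\pf At a zero of $u_x$ we have $\ta=1$, so $\F>0$. From \eqref{sig} and $h_t=-r(\ta-1)$,
\[
\pl_t\frac{\sa_+^4}{h^2}=4\sa_+^3\sa_{xx}+\frac{\sa_+^3}{h^2}\Big(-2(\ta-1)-8(\ta-1)^2+2\ta(\ta-1)\Big)
=4\sa_+^3\sa_{xx}-6\frac{\ta_+^3(\ta-1)^2}{r}.
\]
Integration gives \eqref{lyap}. Since $\int h^{-2}dx\ge L^2/(2\pi)$, we have $\min\sa_+^4\le C\F$. Also $\max\sa_+^2\le\min\sa_+^2+2\int\sa_+|\sa_x|\,dx$. Thus \eqref{sup} follows from \eqref{lyap}. \epf

By \eqref{low}, $\F(0)\le F_*$ for a constant $F_*=F_*(A,B_2)$.

\begin{lem}\label{l4}
Let $T<T_*$, $0<F\le F_*$ and $\La_0\ge1$. Suppose that the set $E=\{x:\La(x,T)\ge\La_0\}$ has measure at most $F/24$. Then the interval
\[
\mathcal I=\{t\in[0,T]:F/2\le\F(t)\le F\}
\]
has length at most $CF^{1/8}\La_0$.
\end{lem}

\pf The proof has two steps. Call $t\in\mathcal I$ good if $|\F'(t)|\le F^{1/2}$, and bad otherwise. Since $\int_{\mathcal I}|\F'|\,dt\le F/2$, the bad times have measure at most $F^{1/2}$.

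{\em Step 1}. We show that the particles outside $E$ soon become thick and stay so. By \eqref{sup}, $\sa\le CF^{1/8}$ at good times. At bad times,
\[
\max\sa_+\le C|\F'|^{1/4}\le CF^{-3/8}|\F'| .
\]
Hence, for $R=C_1F^{1/8}$ with $C_1$ large enough,
\begin{equation}\label{R}
\sa\le R\ \text{ at good times},\qquad \int_{\rm bad}\max\sa_+\,dt\le CF^{5/8}\le R^2 .
\end{equation}
Recall that $h_t=r-\sa$. While $r\ge R$, the function $h$ can decrease only at bad times, and by at most $R^2$ in total. So a particle with $r\ge4R$ at some time in $\mathcal I$ has $r\ge3R$ at all later times in $\mathcal I$.

Let $t'$ be the left endpoint of $\mathcal I$ and $t''=t'+8R\La_0$. We may assume that $t''\in\mathcal I$. If $x\notin E$, then \eqref{Lam} shows that $r(x,\cdot)$ cannot stay below $4R$ on $[t',t'']$. Consequently,
\begin{equation}\label{third}
\ta(x,t)\le1/3\qquad\text{for } x\notin E \text{ and all good times } t\ge t''.
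\end{equation}

{\em Step 2}. Let $t\ge t''$ be good. Where $|\ta-1|\ge1/2$, we have
\[
\ta_+^4=\ta_+^3\sa_+/r\le4R\,\ta_+^3(\ta-1)^2/r .
\]
By \eqref{third}, all other points lie in $E$, and at these points $\ta^4\le6$. Hence \eqref{lyap} gives
\[
F/2\le\F(t)\le R|\F'(t)|+6|E|\le R|\F'(t)|+F/4 .
\]
Thus $|\F'(t)|\ge F/(4R)$, and the good times after $t''$ have measure at most $2R$. Altogether, $|\mathcal I|\le8R\La_0+2R+F^{1/2}\le CF^{1/8}\La_0$. \epf

\subsection{Higher-order estimates}
The goal of this subsection is Lemma \ref{l8}, which says that for the data \eqref{data} few particles have a large exponent. Lemma \ref{l5} shows that the oscillations of $\psi$ survive for a short time. Lemma \ref{l6} bounds all time derivatives without using any spatial regularity of $h$. It allows us to read $\sa_{xx}=(1/h)_{tt}$ as an ODE in $x$, so that on short intervals the tension is smoother than $h$. Lemma \ref{l7} is an inequality of Remez type.

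\begin{lem}\label{l5}
There is $t_\sharp>0$, depending only on $A$ and $B_2$, such that $T_*>t_\sharp$ and, for $t\le t_\sharp$ and $n\ge2$,
\begin{equation}\label{tame}
h\ge c,\qquad \|(h,u)(t)\|_{H^n}\le C_n\big(1+\|(h_0,u_0)\|_{H^n}\big).
\end{equation}
If $(\tilde h,\tilde u)$ is the solution with data $(\tilde h_0,u_0)$, also satisfying \eqref{low}, then for $t\le t_\sharp$
\begin{equation}\label{diff}
\|(h-\tilde h)(t)-(h_0-\tilde h_0)\|_{L^\infty}\le Ct\,\|h_0-\tilde h_0\|_{L^\infty}.
\end{equation}
\end{lem}

\pf Let $X_n=1+\|(h,u)\|_{H^n}^2$. By the Moser inequalities, $\pl_x^n(h^2u_x)-h^2\pl_x^{n+1}u$ and $\pl_x^nr$ are bounded in $L^2$ by $KX_n^{1/2}$. Here $K$ depends only on $n$ and $\|(h,1/h,h_x,u_x)\|_{L^\infty}$. Apply $\pl_x^n$ to
\[
h_t=-h^2u_x,\qquad u_t=(h^2u_x+r)_x,
\]
and multiply by $\pl_x^nh$ and $\pl_x^nu$. The term $\int h^2(\pl_x^{n+1}u)^2dx$ absorbs all occurrences of $\pl_x^{n+1}u$, and we get $X_n'\le K'X_n$ with $K'$ of the same type. For $n=2$, this inequality and $(1/h)_t=u_x$ close on a uniform time interval. Together with \eqref{crit}, this gives $T_*>t_\sharp$, and then \eqref{tame} for all $n$.

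The difference $V=U-\tilde U$ vanishes at $t=0$ and satisfies
\[
V_t-h^2V_{xx}=(h^2-\tilde h^2)\tilde u_x+r-\tilde r .
\]
By the maximum principle, $\|V(t)\|_{L^\infty}\le C\int_0^t\|h-\tilde h\|_{L^\infty}ds$. Since $h=Z-U$ and $Z_t=r$, it follows that
\begin{equation}\label{gron}
\|(h-\tilde h)(t)-(h_0-\tilde h_0)\|_{L^\infty}\le C\int_0^t\|(h-\tilde h)(s)\|_{L^\infty}\,ds .
\end{equation}
Gronwall's inequality now gives \eqref{diff}. \epf

\begin{lem}\label{l6}
Let $p\ge1$ and $n\ge0$. There are constants $C$ and $N$, which may depend on $p$ and $n$, such that the following holds. If $0<\da\le1/2$, $\da^p\le t_2<T_*$ and
\[
\da^p\le h\le\da^{-p}\qquad\text{for } |x-x_0|\le\da^p,\ 0\le t\le t_2,
\]
then
\begin{equation}\label{treg}
|\pl_t^nh|+|\pl_t^n\sa|+|\pl_t^n\sa_x|\le C\da^{-N}\qquad\text{for } |x-x_0|\le\da^p/2,\ \da^p\le t\le t_2 .
\end{equation}
\end{lem}

\pf The proof has two steps. We write $\Gamma$ for any quantity of the form $C\da^{-N}$, and call a norm controlled if it is at most $\Gamma$. Fix $t'\in[\da^p,t_2]$ and let
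\[
Q=\{|x-x_0|\le\da^p\}\times[t'-\tau,t'],
\]
where $\tau\le\da^p$ is chosen below. We shrink $Q$ finitely many times, always keeping its top and the middle half of its base. Each time, $\chi$ denotes a cutoff that equals one on the smaller cylinder and vanishes near the sides and the bottom of the larger one. Equation \eqref{sig} has the form $\sa_t-h^2\sa_{xx}=f(h,\sa)$, and on $Q$
\[
|f|\le\Gamma(1+\sa^2),\qquad |h_t|\le\Gamma(1+|\sa|).
\]
By \eqref{en}, $\|\sa\|_{L^2(Q)}\le\Gamma$, independently of $\tau$.

{\em Step 1}. We control $\sa_x$ in $L^2$ and $\sa$ in $L^4$. Put $v=\chi\sa$, and let $\|\cdot\|$ be the $L^2$ norm on $\{|x-x_0|\le\da^p\}$. Multiplying \eqref{sig} by $2\chi^2\sa/h^2$ gives
\[
\frac d{dt}\int\frac{v^2}{h^2}dx+2\|v_x\|^2\le\Gamma\|\sa\|\,\|v\|_{L^4}^2+\Gamma\tau^{-1}(1+\|\sa\|^2).
\]
Since $\|v\|_{L^4}^2\le C\|v\|^{3/2}\|v_x\|^{1/2}$, the first term on the right is at most
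\[
\|v_x\|^2+\Gamma\|\sa\|^{4/3}\int v^2h^{-2}dx .
\]
By H\"older's inequality, $\Gamma\int_{t'-\tau}^{t'}\|\sa\|^{4/3}dt\le\Gamma'\tau^{1/3}$, with $\Gamma'$ independent of $\tau$. Choose $\tau=\min\{\da^p,\Gamma'^{-3}\}$, so that $\tau^{-1}$ is controlled. Gronwall's inequality then controls $v$ in $L^\infty_tL^2_x\cap L^2_tH^1_x$, and hence in $L^4$. On a smaller cylinder, $\sa$, $\sa_x$ and $f$ are therefore controlled in $L^2$.

{\em Step 2}. Suppose that $w_t-h^2w_{xx}=g$, with $w$, $w_x$ and $g$ controlled in $L^2$ on a cylinder. For $v=\chi w$, the function $v_t-h^2v_{xx}$ is controlled in $L^2$. Multiplying it by $-v_{xx}$ controls $v_x$ in $L^\infty_tL^2_x$ and $v_{xx}$ in $L^2$. Thus, on a smaller cylinder,
\begin{equation}\label{ind}
\|w\|_{L^\infty}+\|w_t\|_{L^2}+\|w_{xx}\|_{L^2}\le\Gamma .
\end{equation}
By Step 1, this holds for $w=\sa$.

Assume \eqref{ind} for $w=\pl_t^i\sa$ with $i<m$. From $h_t=r-\sa$, the derivatives $\pl_t^ih$ with $i\le m$ are controlled in $L^\infty$. The function $w=\pl_t^m\sa$ is controlled in $L^2$, and so is
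\[
g=w_t-h^2w_{xx}=\pl_t^mf+\sum_{i<m}\binom mi\pl_t^{m-i}(h^2)\,\pl_t^i\sa_{xx}.
\]
Since $h_t$ is now controlled in $L^\infty$, the multiplier $\chi^2w/h^2$ controls $w_x$ in $L^2$ on a smaller cylinder. Hence \eqref{ind} holds for $\pl_t^m\sa$, and the induction continues.

This bounds $\pl_t^n\sa$, $\pl_t^nh$ and $\pl_t^n\sa_{xx}=\pl_t^{n+2}(1/h)$. Interpolation in $x$ then bounds $\pl_t^n\sa_x$. \epf

\begin{lem}\label{l7}
Let $\phi(s)=P(s)+a\cos(s+s_0)$, where $P$ is a polynomial of degree at most $K$. For every measurable set $E\subset[0,1]$ of positive measure,
\[
|a|+\max_{[0,1]}|\phi|\le C_K|E|^{-K-2}\sup_E|\phi| .
\]
\end{lem}

\pf Choose $K+3$ points of $E$ with mutual distances at least $|E|/(2K+6)$. Apply the mean value theorem to the divided differences of $\phi$ at these points. For each $0\le i\le K+2$ we obtain $s_i'\in[0,1]$ with
\[
|\phi^{(i)}(s_i')|\le\eta:=C_K|E|^{-K-2}\sup_E|\phi| .
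\]
The cases $i=K+1$ and $i=K+2$ give $|a\cos\alpha|+|a\sin\beta|\le2\eta$ for some $\alpha,\beta$ with $|\alpha-\beta|\le1$. Since $|\cos\alpha|+|\sin\beta|\ge\cos(\alpha-\beta)\ge\cos1$, we get $|a|\le4\eta$. This bounds $\phi^{(K+1)}$ on $[0,1]$. Successive integration from $s_K',\dots,s_0'$ bounds $\phi$. \epf

For $j\ge2$, set
\begin{equation}\label{scales}
\da_j=1/\la_{j-1}=\la_j^{-1/j},\qquad \La_j=j\log\la_j .
\end{equation}

\begin{lem}\label{l8}
For every $k\ge3$ and $A\ge10$ there is an integer $J(k,A)$ with the following property. Let $\psi$ be any function of the form \eqref{psi}, and let $j\ge J(k,A)$ be an index with $k_j=k$. Let $h_0$ be given by \eqref{data}, with $(\bar h_0,u_0)\in\mathcal D(A)$ and $\da_j\le|\ep|\le1/(2A)$. Then
\begin{equation}\label{few}
\big|\{x\in\T:\La(x,T)\ge\La_j\}\big|\le\da_j^2\qquad\text{whenever } T<T_* \text{ and } T\le1/\da_j .
\end{equation}
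\end{lem}

\pf The proof has five steps. Write
\[
\da=\da_j,\quad \la=\la_j,\quad \ell=1/\la=\da^j,\quad a=\ep\ell^k,\quad K=k+1,\quad p=3K+7,\quad t_0=\da^p .
\]
In this proof, constants may also depend on $k$, but not on $j$, $\ep$ or the other terms of the sequence $(k_i)$. We write $O_*(b)$ for a quantity bounded by $C\da^{-N}b$ with such constants $C$ and $N$. Since $\da=\ell^{1/j}$, a factor $O_*(1)$ is smaller than any fixed negative power of $\ell$ when $j$ is large. This is used finitely many times, and it determines $J(k,A)$.

By \eqref{max}, the particles with $\min_{[0,T]}r(x,\cdot)<\da^4$ have measure at most $C\da^{7/2}$. So it suffices to prove that $|S|\le\da^3$, where
\[
S=\Big\{x:\ \La(x,T)\ge\La_j,\ \ \min_{[0,T]}r(x,\cdot)\ge\da^4\Big\}.
\]
Suppose that this fails. Then there is an interval $I$ of length $\ell$ with
\begin{equation}\label{dens}
|S\cap I|\ge\da^3\ell/7 .
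\end{equation}
Fix $x_0\in S\cap I$ and put $\xi=x-x_0$.

{\em Step 1}. We obtain bounds near $x_0$. Define $t_2<T$ by $\La(x_0,t_2)=\La_j/2$. Since $\La(x_0,t)\le t\da^{-4}/2$, we have $t_2>2t_0$ and $\La(x_0,2t_0)\le1$. By \eqref{up}, $h\le C\da^{-2}$ on $[0,T]$. For $|\xi|\le\da^p$ and $t\le t_2$, Lemma \ref{l2} gives
\begin{equation}\label{lower}
h(x,t)\ge h(x_0,t)-C\da^{p/2}-C\da^{-2}\ell^{j/2}\ge\tfrac12h(x_0,t)\ge\tfrac12\da^8,
\end{equation}
because $p\ge19$. So Lemma \ref{l6} applies. For each fixed $n$,
\begin{equation}\label{tO}
\pl_t^n(h,\ 1/h,\ \sa,\ \sa_x)=O_*(1)\qquad\text{on } I\times[t_0,t_2].
\end{equation}

{\em Step 2}. We construct an approximate solution that is polynomial in $\xi$,
\[
H=\sum_{i=0}^KH_i(t)\xi^i,\qquad \Sigma=\sum_{i=0}^K\Sigma_i(t)\xi^i,\qquad t_0\le t\le t_2 .
\]
Set $H_0=h(x_0,\cdot)$, $\Sigma_0=\sa(x_0,\cdot)$ and $\Sigma_1=\sa_x(x_0,\cdot)$. Let $[\,\cdot\,]_i$ denote the coefficient of $\xi^i$ in the Taylor expansion at $\xi=0$. The remaining coefficients are defined recursively by
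\begin{equation}\label{rec}
\begin{aligned}
&i(i-1)\Sigma_i=\pl_t^2[1/H]_{i-2}, && 2\le i\le K,\\
&H_i'=[\sqrt H]_i-\Sigma_i,\qquad H_i(t_2)=0, && 1\le i\le K .
\end{aligned}
\end{equation}
The first equation involves only $H_0,\dots,H_{i-2}$. In the second, $[\sqrt H]_i$ is the sum of $H_i/(2\sqrt{H_0})$ and a polynomial in $H_1,\dots,H_{i-1}$ and $H_0^{-1/2}$. It is thus a linear ODE for $H_i$ with a positive coefficient. We solve it backward in time, so its propagator is at most one. Since $t_2\le1/\da$, induction and \eqref{tO} show that all $H_i$, $\Sigma_i$ and their time derivatives of any fixed order are $O_*(1)$.

On $I$ we therefore have $H=H_0+O_*(\ell)\ge\da^8/2$, and Taylor's theorem gives
\[
H_t=\sqrt H-\Sigma+O_*(\ell^{K+1}),\qquad \Sigma_{xx}=(1/H)_{tt}+O_*(\ell^{K-1}).
\]
Put $y=h-H$ and $q=\sa-\Sigma$. By \eqref{ZU}, on $I\times[t_0,t_2]$,
\begin{align}
&y_t=\frac y{r+\sqrt H}-q+O_*(\ell^{K+1}),\label{yeq}\\
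&q_{xx}=\Big(\frac1h-\frac1H\Big)_{tt}+O_*(\ell^{K-1}),\qquad q=q_x=y=0\ \text{ at } x=x_0 .\label{qeq}
\end{align}

{\em Step 3}. We describe $y$ at time $t_0$. Let $\tilde h$ be the solution with initial velocity $u_0$ and
\[
\tilde h_0=\bar h_0+\ep\sum_{i<j}\la_i^{-k_i}\cos(\la_ix).
\]
As $(k_i)$ is nondecreasing, $|h_0-\tilde h_0-a\cos\la x|\le2|a|\ell$. Moreover,
\[
\|(\tilde h_0,u_0)\|_{H^{K+2}}\le C\la_{j-1}^{K+2}=O_*(1).
\]
For large $j$ we have $t_0\le t_\sharp$. By \eqref{tame}, $\tilde h(\cdot,t_0)$ is then $O_*(1)$ in $C^{K+1}$. So on $I$ it differs from a polynomial of degree $K$ by $O_*(\ell^{K+1})$. Since $|a|\ge\da\ell^k$, this error is at most $t_0|a|$. Using \eqref{diff}, we conclude that
\begin{equation}\label{shape}
y(x,t_0)=P(\xi)+a\cos\la x+e(x),\qquad \deg P\le K,\quad |e|\le Ct_0|a|\quad\text{on } I .
\end{equation}

Let $Y_0=\max_I|y(\cdot,t_0)|$. Lemma \ref{l7}, rescaled to $I$ and applied with $E$ the whole interval, gives $|a|\le C(Y_0+t_0|a|)$. Hence $Y_0\ge c|a|$. On the other hand, $y(x_0,t_0)=0$ and $|h-\tilde h|\le C|a|$ at $t=t_0$, while $\tilde h_x$ and $H_x$ are $O_*(1)$. Hence $Y_0=O_*(\ell)$. For large $j$, therefore,
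\begin{equation}\label{Y0}
\ell^K\le Y_0\le\ell^{1/2}.
\end{equation}

{\em Step 4}. We show that $y$ is amplified without changing its shape. Set
\[
G(t)=e^{\La(x_0,t)-\La(x_0,t_0)},\qquad Y(t)=\max\big\{|y(x,s)|:\ x\in I,\ t_0\le s\le\max(t,2t_0)\big\}.
\]
Let $g=1/h-1/H$ and $t\in[t_0,t_2]$. Choose a time interval of length $t_0$ that contains $t$ and lies in $[t_0,\max(t,2t_0)]$. On it, $g=O_*(Y(t))$ and $\pl_t^{4K}g=O_*(1)$. Interpolation between these two bounds, together with $Y(t)\ge\ell^K$, yields
\[
g_{tt}=O_*\big(Y(t)+Y(t)^{1-\frac1{2K}}\big)=O_*\big(\ell^{-1/2}Y(t)\big).
\]
Integrating \eqref{qeq} twice from $x_0$, we get $q=O_*(\ell^{3/2}Y+\ell^{K+1})=O_*(\ell Y)$. So \eqref{yeq} becomes
\begin{equation}\label{yode}
y_t=\frac y{r+\sqrt H}+O_*(\ell Y).
\end{equation}
On $[t_0,2t_0]$ this gives $Y(2t_0)\le Y_0+Ct_0\da^{-4}Y(2t_0)$. Hence $Y(2t_0)\le2Y_0$.

Define $t_1$ by $G(t_1)Y_0=\ell^{1/4}$. By \eqref{Y0}, this time exists in $(2t_0,t_2)$, and
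\begin{equation}\label{t1}
\La(x_0,t_1)\le1+K\log\la\le\La_j/4 .
\end{equation}
As long as $t\le t_1$ and $Y\le3GY_0$, we have
\[
\frac1{r+\sqrt H}-\frac1{2r(x_0,t)}=O_*(|y|+\ell)=O_*(\ell^{1/4}).
\]
Then \eqref{yode} gives $(y/G)_t=O_*(\ell^{1/4}Y_0)$. The time elapsed is at most $1/\da$, so
\begin{equation}\label{amp}
\Big|\frac{y(x,t)}{G(t)}-y(x,t_0)\Big|\le\ell^{1/5}Y_0,\qquad x\in I .
\end{equation}
As $G$ is increasing, this improves the assumed bound to $Y\le2GY_0$. By continuity, \eqref{amp} holds up to $t=t_1$.

{\em Step 5}. We reach a contradiction. Let $x\in S\cap I$. By \eqref{lower} and \eqref{t1},
\[
\La(x,t_1)\le2\La(x_0,t_1)\le\La_j/2 .
\]
Thus the exponents of both $x$ and $x_0$ increase by at least $\La_j/2$ on $[t_1,T]$. Applying Lemma \ref{l2} to this pair in both orders, we find
\[
|h(x,t_1)-h(x_0,t_1)|\le C\ell^{1/2}+C\da^{-2}\ell^{j/2}\le C\ell^{1/2}.
\]
Since $H=h(x_0,\cdot)+O_*(\ell)$, it follows that $|y(x,t_1)|\le C\ell^{1/2}=C\ell^{1/4}G(t_1)Y_0$. By \eqref{amp},
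\[
|y(x,t_0)|\le2\ell^{1/5}Y_0\qquad\text{for all } x\in S\cap I .
\]
Now apply Lemma \ref{l7} to $P(\xi)+a\cos\la x$ on the set $S\cap I$. In view of \eqref{dens} and \eqref{shape},
\[
|a|+Y_0\le C\da^{-3(K+2)}\big(\ell^{1/5}Y_0+t_0|a|\big)=O_*(\ell^{1/5})Y_0+C\da|a| .
\]
For large $j$ the right-hand side is at most $(|a|+Y_0)/2$. This is impossible, since $a\neq0$. \epf

\subsection{Finiteness of the lifespan}
We first choose $\psi$. For an integer $k\ge3$, put $J_k=J(k,\max\{k,10\})$. Define
\[
k_j=\max\big(\{3\}\cup\{k:\ 3\le k\le j,\ J_k\le j\}\big).
\]
This sequence is nondecreasing and unbounded, and it depends only on $(B_n)$.

Fix $A$. The classes $\mathcal D(A)$ increase with $A$. For all large $j$ we have $k_j\ge A$ and $J_{k_j}\le j$. Hence there is $j_1=j_1(A)\ge3$ such that \eqref{few} holds for all data in Theorem \ref{thm1} and all $j\ge j_1$ with $\da_j\le|\ep|$.

Let $j_0\ge j_1$ satisfy $\da_{j_0}\le|\ep|$. Let $T<T_*$ with $T\le1/\da_{j_0}$. Given $F=2^{-n}F_*$ with $n\ge0$, let $j\ge j_0$ be the least index with $\da_j^2\le F/24$. If $j>j_0$, then $\la_{j-2}^2<24/F$, and so
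\[
\La_j=j^2(j-1)\log\la_{j-2}\le C(\log\la_{j-2})^2\le C(1+n)^2 .
\]
In either case $\La_j\le C(1+n)^2\La_{j_0}$. By \eqref{few} and Lemma \ref{l4},
\[
\big|\{t\in[0,T]:\ 2^{-n-1}F_*\le\F(t)\le2^{-n}F_*\}\big|\le C2^{-n/8}(1+n)^2\La_{j_0}.
\]
By Lemma \ref{l3}, $0<\F\le F_*$ on $[0,T]$. These sets therefore cover $[0,T]$. Summing over $n$ gives
\begin{equation}\label{Tb}
T\le C_2\La_{j_0},
\end{equation}
where $C_2$ depends only on $A$ and $(B_n)$.

Increase $j_1$ so that $C_2\La_j<1/\da_j$ for all $j\ge j_1$. This is possible because $\La_j=j^2\log(1/\da_j)$. If $T_*>C_2\La_{j_0}$, we could then choose $T$ slightly larger than $C_2\La_{j_0}$, contradicting \eqref{Tb}. Hence
\[
T_*\le C_2\La_{j_0}<\infty .
\]

Finally, take the least $j_0\ge j_1$ with $\da_{j_0}\le|\ep|$. If $j_0=j_1$, then $\La_{j_0}\le C$. Otherwise $\la_{j_0-2}<1/|\ep|$, which gives
\[
j_0\le C\log\log(1/|\ep|),\qquad \La_{j_0}\le j_0^3\log(1/|\ep|).
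\]
This proves \eqref{life} and completes the proof of Theorem \ref{thm1}. \epf

\section{Density of Pinching Data and Behavior at Pinch-Off}
In this section we prove Theorem \ref{thm2} and the lower bound in Remark \ref{rmk}.

Normalize the volume as in Section 2, and let $(\bar h_0,u_0)$ be the Lagrangian form of the given data. Choose $B_n=1+\|(\bar h_0,u_0)\|_{H^n}$, and let $\psi$ be given by Theorem \ref{thm1}. For small $\ep>0$, put
\[
h_0^\ep=c_\ep(\bar h_0+\ep\psi),\qquad c_\ep=\frac1L\int\frac{dx}{\bar h_0+\ep\psi}.
\]
Then $c_\ep\to1$ as $\ep\to0$. The data $(h_0^\ep,u_0)$ have length $L$ and the same volume as before. The pairs $(c_\ep\bar h_0,u_0)$ lie in one class $\mathcal D(A)$. Theorem \ref{thm1}, with amplitude $c_\ep\ep$, shows that the corresponding solutions pinch off in finite time. The position maps $z^\ep(x)=\int_0^xdx'/h_0^\ep(x')$ are diffeomorphisms, and they converge in $C^\infty$ to the position map of $\bar h_0$. Hence the Eulerian data converge in $C^\infty$ to $(r_0,u_0)$. This proves the first assertion.

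Next, consider any smooth solution with $T_*<\infty$. Its data satisfy \eqref{low} for suitable $A$ and $B_2$. The last two terms of \eqref{sig} add up to at most $1/32$. The maximum principle therefore gives
\[
\sa\le C_3:=\max_x\sa_+(x,0)+T_*/32 .
\]
By \eqref{up}, $Z_t=r$ is bounded, so $Z$ converges uniformly as $t\to T_*$. The function $U-C_3t$ is nonincreasing in $t$. It is bounded because $U=Z-h$, and it is equicontinuous in $x$ by \eqref{en}. So $U$ converges uniformly as well. Thus $h(\cdot,t)$ converges uniformly to a continuous function $h_*\ge0$.

By \eqref{crit}, $h_*$ has a zero. By Fatou's lemma, $\int h_*^{-1}dx\le L$, so the zero set has measure zero. If $h_*(x_*)=0$, then $h_t=r-\sa\ge-C_3$ yields $h(x_*,t)\le C_3(T_*-t)$. This is \eqref{rate}, and Theorem \ref{thm2} is proved.

Finally, let $\bar h_0=1$ and $u_0=0$. The derivation of \eqref{gron} with $(\tilde h,\tilde u)=(1,0)$ is valid as long as $1/2\le h\le2$. It gives $\|h(t)-1\|_{L^\infty}\le|\ep|e^{Ct}$ on this time interval. By \eqref{crit}, $T_*\ge c\log(1/|\ep|)$, as stated in Remark \ref{rmk}. \epf

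\end{document}
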